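\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Equilibria with trapped Langmuir modes]{Asymptotic stability of equilibria with trapped Langmuir modes for the electron Euler--Poisson system in $3D$}
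\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 35Q35, 35B40}

\begin{abstract}
We prove that, for a generic pressure law and a generic nonuniform ion background without trapped sound rays, the equilibrium of the $3D$ electron Euler--Poisson system is asymptotically stable under small irrotational perturbations. The equilibrium may be far from constant and may carry any number of localized Langmuir modes, of arbitrarily low frequency. The perturbation need not be neutral or localized. There is no dissipation: the modes lose their energy by nonlinear radiation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation of the equation}

Electrons with density $\rho$ and velocity $u$, moving in $\R^3$ through immobile ions with density $b(x)$, obey
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
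\partial_tu+u\cdot\nabla u+\nabla h(\rho)=\nabla\phi,\\
\Delta\phi=\rho-b.
\end{array}\right.
\end{equation}
The enthalpy $h\in C^\infty(0,\infty)$ is related to the pressure by $p'(\rho)=\rho h'(\rho)>0$. We normalize $h(1)=0$, $h'(1)=1$ and $b\to1$ at infinity. All flows in this paper are irrotational.

Every positive $\rho_e\in1+\mathcal S(\R^3)$ defines an equilibrium $(\rho_e,0)$, with background $b=\rho_e-\Delta h(\rho_e)$ and sound speed $c_e=p'(\rho_e)^{1/2}$. We call it \emph{nontrapping} if every trajectory of the Hamiltonian $c_e(x)|\xi|$ tends to spatial infinity. This holds if $x\cdot\nabla c_e<c_e$, and in particular for every isothermal equilibrium. Let $\mathcal P$ be the set of nontrapping pairs $(h,\rho_e)$, with the topology of $C^\infty_{loc}\times\mathcal S$.

When $\rho_e\equiv1$, the linearization is the Klein--Gordon equation, and its dispersion prevents small waves from forming shocks. In general the local plasma frequency is $\sqrt{\rho_e}$, so a cavity in the density acts as a potential well. It traps Langmuir modes with frequencies below $1$, and linear solutions do not decay. These modes keep compressing the fluid, and one might expect them to produce a shock eventually. We show that generically they do not, for three reasons.
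\begin{enumerate}
\item The nonlinearity generates harmonics of the modes. Those with frequency above $1$ carry energy to infinity. This process is slow. If the $r$-th harmonic is the first to escape, the mode formally decays like $t^{-1/(2r-2)}$ and its radiation like $t^{-r/(2r-2)}$. Neither rate is integrable, although the second is square integrable.
\item The modes are localized, and short waves cross the cavity in finite time. A local energy estimate at the top order of differentiation therefore needs only the smallness of the modes, and not their decay.
\item The radiation is not localized, but it does not resonate with short waves. After a normal form correction it enters the local energy estimate quadratically, so square integrability suffices.
\end{enumerate}

\subsection{Main result}

\begin{thm}\label{main}
There are an integer $N_0$ and an open dense set $\mathcal G\subset\mathcal P$ with the following property. Let $(h,\rho_e)\in\mathcal G$ and let $N\ge N_0$ be odd. If $\operatorname{curl}u_0=0$ and
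\[
\eps=\|\nabla\Delta^{-1}(\rho_0-\rho_e)\|_{L^2}+\|(\rho_0-\rho_e,u_0)\|_{H^N}
\]
is small enough, then \eqref{EP} has a unique global solution with data $(\rho_0,u_0)$, and
\[
\sup_{t\ge0}\|(\rho-\rho_e,u)(t)\|_{H^N}\lesssim\eps,\qquad \lim_{t\to+\infty}\|(\rho-\rho_e,u)(t)\|_{L^\infty}=0.
\]
The solution scatters to a free Klein--Gordon wave, as stated in Corollary~\ref{scat}.
\end{thm}

The first term in $\eps$ is controlled by $\|\rho_0-\rho_e\|_{L^{6/5}}$, so the perturbation may be charged. The set $\mathcal G$ is defined by the conditions (H1)--(H3) of Section~\ref{prelim}. It contains the constant equilibrium for every $h$, as well as equilibria with arbitrarily many modes of arbitrarily low frequency. Density is proved for the pair $(h,\rho_e)$. For a prescribed pressure law, the conclusion holds whenever (H1)--(H3) do, but we do not prove density in $\rho_e$ alone.

For a constant background, stability is due to Guo \cite{Guo} for neutral perturbations, and to Germain, Masmoudi and Pausader \cite{GMP} for charged ones. See \cite{IP,LW,GHZ} for lower dimensions, \cite{GIP} for two fluids, and \cite{HY} for data without spatial decay. The published stability theorems that we know for nonconstant $b$ use dissipation, such as relaxation \cite{GS} or viscosity \cite{TWW}. Without it, spherically symmetric weak solutions are constructed in \cite{CHWY}.

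Radiation damping of bound states goes back to Sigal \cite{Sig} and to Soffer and Weinstein \cite{SW}. Bambusi and Cuccagna \cite{BC} treated any number of modes for semilinear Klein--Gordon equations with cubic or higher nonlinearity; see also \cite{LLY}. The closest result is that of L\'eger and Pusateri \cite{LP}. It concerns the semilinear quadratic equation with one mode of frequency above $1/2$, assumes the Fermi golden rule, and gives sharp decay rates. We obtain no pointwise rates. On the other hand, \eqref{EP} is both quadratic and quasilinear, we allow any number of modes of any frequency, and we prove that the required golden rules hold generically.

We use the refined profiles of Cuccagna and Maeda \cite{CM}, and Shatah's normal form \cite{Sha} combined with Strichartz estimates as in \cite{GSh}. We take the normal form with respect to the flat flow; a related comparison of flat and perturbed flows appears in \cite{LPPSS}. The main step is Lemma~\ref{energy}, which combines Doi's exponential weight \cite{Doi} with a cubic correction in the spirit of \cite{HITW}. The genericity proof starts from classical perturbation arguments \cite{Uhl,AHS}, and uses flat regions of $\rho_e$ to localize variations of the pressure law in space.

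\section{Notations}

\begin{itemize}
\item Constants in $\lesssim$ and $O(\cdot)$ may depend on $h,\rho_e,N$, but not on $T,\eps,\delta$. In an index of regularity, $C$ is an integer independent of $N$.
\item $\jx=(1+|x|^2)^{1/2}$, $\Lambda=\la\nabla\ra$, $K=\nabla\Delta^{-1}$ and $\Pi=K\dv$. The projection $\Pi$ onto gradients is bounded on $L^p$ for $1<p<\infty$. It is also bounded on $\jx^{-1}L^2$, since $\jx^2$ is an $A_2$ weight.
\item $\chi$ is a smooth cutoff, $0\le\chi\le1$, equal to $1$ on the unit ball.
\item For a pair of gradient fields $U=(E,u)$ we write $n=\dv E$, $d=\dv u$ and $\alpha_\pm=\Lambda E\pm iu$. We set
\[
\|U\|_{\cH^s}=\|E\|_{H^{s+1}}+\|u\|_{H^s},\qquad \|U\|_{D^s}=\|U\|_{W^{s,6}}+\|\jx^{-1}U\|_{H^s}.
\]
\item $X=\jx^{-4}L^2$. The space $\cY$ consists of the pairs $\Pi f$, where $f$ and all its derivatives are $O(\jx^{-6})$. Elements of $\cY$ and their derivatives are $O(\jx^{-3})$.
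\item $S^{i,j}$ is the class of symbols with $|\partial_x^\beta\partial_\xi^\gamma q|\lesssim\la\xi\ra^{i-|\gamma|}\jx^{j-|\beta|}$. The product of $L^2$ is $(\cdot,\cdot)$.
\end{itemize}

\section{Preliminary steps}\label{prelim}

Let $E=\nabla\phi-\nabla h(\rho_e)$, so that $n=\rho-\rho_e$, and let $a=h'(\rho_e)$. Then $U=(E,u)$ solves
\begin{equation}\label{eqU}
\partial_tU=\cL U+\cN(U),
\end{equation}
where
\begin{align*}
\cL U&=\big(-\Pi(\rho_eu),\ E-\nabla(an)\big),\\
\cN(U)&=\big(-\Pi(nu),\ -\nabla[\tfrac12|u|^2+h(\rho_e+n)-h(\rho_e)-an]\big).
\end{align*}
For $\rho_e\equiv1$ these operators are denoted by $\cL_0$ and $\cN^\flat$, and the quadratic part of $\cN^\flat(U)$ by $\cN_0(U,U)$. Thus $\cL_0U=(-u,\Lambda^2E)$, and $\partial_t\alpha_\pm=\pm i\Lambda\alpha_\pm$ under the flat linear flow. We put $\cV=\cL-\cL_0$.

The system is Hamiltonian: $\sigma(\cL U+\cN(U),U')=H'(U)U'$, with
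\begin{align*}
\sigma(U,U')&=\int (u\cdot E'-E\cdot u')\,dx,\\
H(U)&=\int\Big(\frac{|E|^2+\rho|u|^2}2+\int_0^n[h(\rho_e+s)-h(\rho_e)]ds\Big)dx.
\end{align*}
The operator $\cL$ is skew-adjoint on $\cH^0$ for the product
\[
\la U,U'\ra=\sigma(\cL U,\overline{U'})=\int\big(E\cdot\overline{E'}+an\overline{n'}+\rho_eu\cdot\overline{u'}\big)dx.
\]

The linearized density solves $\partial_t^2n+Ln=0$, where
\begin{equation}\label{defL}
\begin{split}
Ln&=\dv\big(\rho_e(Kn-\nabla(an))\big)=(1-\Delta+V)n,\\
Vn&=\dv\big((\rho_e-1)Kn-\rho_e\nabla(an)+\nabla n\big).
\end{split}
\end{equation}
The operator $L$ is self-adjoint for $[n,n']=\int(Kn\cdot K\overline{n'}+an\overline{n'})$, and
\[
[Ln,n]=\int\rho_e|Kn-\nabla(an)|^2\ge(\min\rho_e)[n,n].
\]
Suppose that $\rho_e$ equals a constant $\varrho<1$ on a ball of large radius $R$. The test functions $\Delta(\psi(x/R))$ then give $L$ as many eigenvalues near $\varrho$ as we wish. This justifies the remark on the number of modes made after Theorem~\ref{main}.

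Let $R_0(k)=(-\Delta-k^2)^{-1}$, extended from $\im k>0$ to real $k$ as in Section~\ref{linear}. Our first condition excludes a threshold resonance and embedded eigenvalues.

\smallskip
\noindent\textbf{(H1)} \emph{For every real $k$, $I+VR_0(k)$ is injective on $X$.}
\smallskip

By Lemma~\ref{local}, $L$ then has finitely many eigenvalues $\lambda_j^2$, with $0<\lambda_1\le\dots\le\lambda_J<1$. Let $n_j$ be real orthonormal eigenfunctions, and let $\Phi_j$ be the solution of $\cL\Phi_j=-i\lambda_j\Phi_j$ with density $n_j$. Let $P_d$ be the projection onto the span of the $\Phi_j,\overline{\Phi_j}$, and $P_c=I-P_d$. For $m\in\mathbb Z^J$ put $\omega_m=\sum m_j\lambda_j$.

\smallskip
\noindent\textbf{(H2)} \emph{$\omega_m\notin\{0,1\}$ whenever $0<|m|\le2+2/\lambda_1$.}
\smallskip

Let $\cM$ be the finite set of $m\in\mathbb N^J$ which are minimal, componentwise, subject to $\omega_m>1$. For $z\in\mathbb C^J$, the monomials $z^m$ with $m\in\cM$ are the first harmonics that can radiate. They have degree at least two and include a power of each $z_j$. All lower harmonics can be absorbed into an approximate solution.

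\begin{lem}\label{profile}
Assume \textup{(H1)} and \textup{(H2)}. There are polynomials in $z,\bar z$,
\[
\Phi[z]=2\re\sum_jz_j\Phi_j+O(|z|^2)\in\cY,\qquad \Omega_j(z)=z_j\big(-i\lambda_j+O(|z|^2)\big),
\]
with $\Phi[z]$ real, and smooth $\cY$-valued functions $G_m[z]$ near $z=0$, such that
\begin{equation}\label{res}
\cR[z]:=\cL\Phi[z]+\cN(\Phi[z])-\Phi'[z]\Omega(z)=2\re\sum_{m\in\cM}z^mG_m[z].
\end{equation}
\end{lem}

\begin{proof}
Suppose that $|\omega|<1$, $G\in\cY$, and $\Psi\in\cH^0$ solves $(\cL+i\omega)\Psi=G$. By elliptic regularity $\cV\Psi\in\cY$. Hence $\Psi=(\cL_0+i\omega)^{-1}(G-\cV\Psi)\in\cY$, since this resolvent has a smooth symbol. In particular $\Phi_j\in\cY$. The nonlinearity also preserves $\cY$.

Call $z^m\bar z^{m'}$ subcritical if $\omega_m<1$ and $\omega_{m'}<1$. There are finitely many such monomials. The others are exactly the multiples of some $z^m$ or $\bar z^m$ with $m\in\cM$. We build $\Phi$ from subcritical monomials, by induction on the degree, so that none of them occurs in the Taylor series of $\cR$.

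The coefficient $\Psi$ of $z^m\bar z^{m'}$ must solve $(\cL+i\omega)\Psi=G$, where $\omega=\omega_m-\omega_{m'}\in(-1,1)$ and $G\in\cY$ is already known. There is a unique solution unless $\omega=\pm\lambda_j$. If $\omega=\lambda_j$, then by (H2) the monomial is $z_j$ times a monomial in the $|z_i|^2$. Adding a suitable multiple of it to $\Omega_j$ makes $G$ orthogonal to $\Phi_j$, and we take $\Psi\perp\Phi_j$. The case $\omega=-\lambda_j$ is the complex conjugate. Taylor's formula gives \eqref{res}.
\end{proof}

We write $G_m=G_m[0]$. It is the coefficient of $z^m$ in $\cN(\Phi[z])$. For $G,G'\in\cY$ set
\[
\Gamma_\omega(G,G')=\int_\R e^{i\omega t}\la e^{t\cL}P_cG,G'\ra\,dt.
\]
The integral converges by Lemma~\ref{local}, and $\Gamma_\omega$ is a nonnegative Hermitian form by the spectral theorem. The last condition is the Fermi golden rule.

\smallskip
\noindent\textbf{(H3)} \emph{$\Gamma_m:=\Gamma_{\omega_m}(G_m,G_m)>0$ for every $m\in\cM$.}
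\smallskip

If $J=0$, then (H2) and (H3) are empty and $\Phi=0$.

\begin{prop}\label{generic}
The set $\mathcal G$ of pairs satisfying \textup{(H1)--(H3)} is open and dense in $\mathcal P$.
\end{prop}

The form $\sigma$ is nondegenerate on the range of $P_d$. By the implicit function theorem, every small $U\in\cH^0$ has a unique decomposition
\begin{equation}\label{mod}
U=\Phi[z]+\eta,\qquad \sigma(\eta,\Phi'[z]v)=0\quad\text{for all }v\in\mathbb C^J,
\end{equation}
with $z$ small. From now on $E,u,n,d,\alpha_\pm$ refer to $\eta$ when a solution is so decomposed. Let $N$ be odd and large, let $M=\lfloor3N/4\rfloor$, and set
\begin{gather*}
D(t)=\|\eta\|_{D^M},\qquad \ell(t)=\|\jx^{-1}(n,u)\|_{H^N},\qquad Z(t)=\sum_{m\in\cM}|z^m|,\\
I_T=\|D+\ell+Z\|_{L^2(0,T)}.
\end{gather*}

Local existence, uniqueness and continuation in $\cH^N$ follow from the usual theory of symmetric hyperbolic systems. The global bound in Theorem~\ref{main} is therefore a consequence of the next proposition.

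\begin{prop}\label{apriori}
Let $(h,\rho_e)\in\mathcal G$. There is $\delta>0$ such that, if $U\in C([0,T];\cH^N)$ solves \eqref{eqU} and $\sup_{[0,T]}\|U\|_{\cH^N}\le\delta$, then
\[
\sup_{[0,T]}\|U\|_{\cH^N}+I_T\lesssim\eps:=\|U(0)\|_{\cH^N},
\]
uniformly in $T$.
\end{prop}

\section{Proof of Proposition \ref{apriori}}

By approximating the data, we may assume that the solution is smooth. We have $|z|+D+\|\eta\|_{\cH^N}\lesssim\delta$, and conservation of $H$ gives $|z|+\|\eta\|_{\cH^0}\lesssim\eps$. With $\beta=\dot z-\Omega(z)$,
\begin{equation}\label{eqeta}
\partial_t\eta=\cL\eta+\cN(\Phi+\eta)-\cN(\Phi)+\cR-\Phi'\beta.
\end{equation}

Pair this equation with $\Phi'v$ by means of $\sigma$. Differentiating \eqref{mod} gives
\begin{equation}\label{dmod}
\sigma(\partial_t\eta,\Phi'v)=-\sigma(\eta,\Phi''(\dot z,v)).
\end{equation}
Also $\sigma(\cL\eta,\Phi'v)=-\sigma(\eta,\cL\Phi'v)=O(\delta D|v|)$, because $\cL$ preserves the range of $\Phi'[0]$. Together with \eqref{mod} and the form of $\Omega$, this yields
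\begin{equation}\label{ode}
\begin{gathered}
|\beta|\lesssim\delta D+Z,\qquad \|P_d\eta\|_{D^M}\lesssim\delta D,\\
\frac d{dt}z^m=-i\omega_mz^m+O(\delta(D+Z))\quad(m\in\cM).
\end{gathered}
\end{equation}

We also view \eqref{eqeta} as a forced flat equation:
\[
F:=\partial_t\eta-\cL_0\eta=F^\flat+F^\sharp,\qquad F^\flat=\cN^\flat(\eta).
\]
Here $F^\sharp$ is $\Pi$ applied to terms which each contain a factor $O(\jx^{-3})$, coming from $\rho_e-1$ or $\Phi$, or which belong to $\cR-\Phi'\beta$. Since $\jx^{-2}\in L^3$, H\"older's inequality gives
\begin{equation}\label{F}
\begin{gathered}
\|F\|_{\cH^{N-1}}+\|F^\sharp\|_{W^{N-2,6/5}}\lesssim\ell+D+Z,\\
\|\jx F^\sharp\|_{H^{M-2}}\lesssim D+Z,\qquad \|F^\flat\|_{W^{M-2,6}}\lesssim D^2.
\end{gathered}
\end{equation}

We first show that $\eta$ is essentially the radiation emitted by the modes. Put
\[
\cR_0=2\re\sum_{m\in\cM}z^mG_m,\qquad \eta_1(t)=\int_0^te^{s\cL}P_c\cR_0(t-s)\,ds.
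\]

\begin{lem}\label{radiation}
We have $\|\eta_1\|_{L^2_tD^M}\lesssim\|Z\|_{L^2}$ and $\|\eta-\eta_1\|_{L^2_tD^M}\lesssim\eps+\delta I_T$.
\end{lem}

\begin{proof}
The first bound is Lemma~\ref{stri}. For the second, write
\[
\partial_t\eta=\cL\eta+\cN_0(\eta,\eta)+\cR_0+\mathcal E.
\]
We claim that
\begin{equation}\label{Eb}
\|P_c\mathcal E\|_{W^{M+C,6/5}}\lesssim\delta(\ell+D+Z).
\end{equation}
Indeed, $\cR-\cR_0$ and $P_c\Phi'\beta$ are $O(\delta(D+Z))$ in $\cY$. Terms containing both $\Phi$ and $\eta$, or two factors $\eta$ and a Schwartz coefficient, are estimated as in \eqref{F}, with an additional factor $\delta$. The remaining terms are at least cubic in $\eta$. In these we put the least differentiated factor in $L^6$, two others in $L^3$, and any further ones in $L^\infty$, which gives $O(\delta^2D)$.

Let $B=B(\eta,\eta)$ be the normal form \eqref{nf}. Then $\tilde\eta=P_c(\eta-B)-\eta_1$ solves
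\[
(\partial_t-\cL)\tilde\eta=P_c\big[\mathcal E+\cV B-B(F,\eta)-B(\eta,F)\big],\qquad\|\tilde\eta(0)\|_{H^{M+C}}\lesssim\eps.
\]
We use \eqref{holder} and Leibniz's rule. The pairing $L^6\times L^3$ gives $\|B\|_{H^{M+C}}\lesssim\delta D$. This controls $P_cB$ in $D^M$ and $\cV B$ in $W^{M+C,6/5}$. For $F^\sharp$ we use $L^{6/5}\times L^\infty$ and \eqref{F}, and for $F^\flat$ the cubic estimate just described. Thus
\begin{equation}\label{BF}
\|B(F,\eta)\|_{W^{M+C,6/5}}+\|B(\eta,F)\|_{W^{M+C,6/5}}\lesssim\delta(\ell+D+Z).
\end{equation}
The derivative counts are admissible because $M+C\le N-2$ and $M/2+C\le M$. Lemma~\ref{stri} and \eqref{ode} finish the proof.
\end{proof}

Next we show that the emission of radiation drains the energy of the modes.

\begin{lem}\label{fgr}
We have $\|Z\|_{L^2(0,T)}\lesssim\eps+\delta^{1/2}I_T$.
\end{lem}

\begin{proof}
Let $\dot\Phi=\Phi'\dot z$. The Hamiltonian structure and \eqref{dmod} with $v=\dot z$ give
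\[
H'(\Phi+\eta)\dot\Phi=\sigma(\partial_tU,\dot\Phi)=-\sigma(\eta,\Phi''(\dot z,\dot z)).
\]
The left side equals $\frac d{dt}H(\Phi)+H''(\Phi)(\eta,\dot\Phi)+O(\delta D^2)$. Differentiating \eqref{res} in the direction $\dot z$ and using \eqref{mod}, we find
\[
H''(\Phi)(\dot\Phi,\eta)=\sigma\big(\Phi''(\dot z,\Omega)+\cR'\dot z,\eta\big).
\]
The terms containing $\Phi''$ combine into $\sigma(\Phi''(\dot z,\beta),\eta)$. By \eqref{ode},
\begin{equation}\label{dH}
\frac d{dt}H(\Phi)=-2\re\sum_{m\in\cM}\sigma(-i\omega_mz^mG_m,\eta)+O(\delta(D+Z)^2).
\end{equation}
Since $G_m\in\cY$, we have $|\sigma(G_m,\eta)|\lesssim\|\jx^{-4}\eta\|_{L^2}$.

Extend $z$ by zero to $t<0$. For $s>0$, \eqref{ode} implies
\[
\|z^m(\cdot-s)-e^{i\omega_ms}z^m\|_{L^2(0,T)}\lesssim\min\big(I_T,\ s\delta I_T+s^{1/2}\eps^2\big).
\]
Integrate this against the decay rate $\la s\ra^{-3/2}$ of Lemma~\ref{local}, splitting at $s=1/\delta$. With Lemma~\ref{radiation} and $\eps\le\delta$, we obtain
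\[
\Big\|\jx^{-4}\Big(\eta-2\re\sum_mz^mY_m\Big)\Big\|_{L^2_{t,x}}\lesssim\eps+\delta^{1/2}I_T,
\qquad Y_m=\int_0^\infty e^{i\omega_ms}e^{s\cL}P_cG_m\,ds.
\]

Substitute this in \eqref{dH} and integrate in time. By (H2), the products $z^mz^{m'}$, and the products $z^m\bar z^{m'}$ with $m\ne m'$, have nonzero frequency. By \eqref{ode} and an integration by parts, they contribute $O(\eps^2+\delta I_T^2)$.

To compute the diagonal terms, let $\mu$ be the spectral measure of $P_cG_m$ for $i\cL$. It has a continuous density, by Lemma~\ref{local}. Since $\sigma(G,\overline Y)=\la\cL^{-1}G,Y\ra$,
\[
2\re\sigma(-i\omega_mG_m,\overline{Y_m})=2\re\int_0^\infty\!\!\int\frac{\omega_m}\tau e^{i(\tau-\omega_m)s}d\mu(\tau)\,ds=2\pi\mu'(\omega_m)=\Gamma_m.
\]
As $H(\Phi)=O(\eps^2)$, we conclude that
\[
\sum_m\Gamma_m\|z^m\|_{L^2}^2\lesssim\eps^2+\|Z\|_{L^2}(\eps+\delta^{1/2}I_T)+\delta I_T^2.
\]
The lemma follows from (H3).
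\end{proof}

Lemma~\ref{radiation} loses derivatives. The following estimate recovers them, and it involves $D$ and $Z$ only through their squares.

\begin{lem}\label{energy}
We have
\[
\sup_{[0,T]}\|\eta\|_{\cH^N}^2+\int_0^T\ell^2\,dt\lesssim\eps^2+\int_0^T(D^2+Z^2)\,dt.
\]
\end{lem}

\begin{proof}
Call a quantity \emph{admissible} if it is $O\big(\delta\ell^2+(\ell+D+Z)(D+Z)\big)$.

\emph{Step 1: the top order equation.} Let $u_*$ be the velocity component of $\Phi$. Let $\rho$ and $v=u_*+u$ be the full density and velocity, $\rho_*=\rho-n$, and $c=p'(\rho)^{1/2}$. The divergence of \eqref{eqeta} reads
\begin{align*}
(\partial_t+v\cdot\nabla)n+\rho d&=-u\cdot\nabla\rho_*-n\dv u_*+r_1,\\
(\partial_t+v\cdot\nabla)d+\Delta(h(\rho)-h(\rho_*))-n&=-u\cdot\nabla\dv u_*-|\nabla v|^2+|\nabla u_*|^2+r_2,
\end{align*}
where $r_1,r_2$ and their derivatives are $O((D+Z)\jx^{-6})$. Define
\[
w=\sqrt{h'(\rho)}\,\Lambda^Nn+i\sqrt\rho\,\Lambda^{N-1}d.
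\]
Elliptic regularity shows that $\|\eta\|_{\cH^N}\simeq\|w\|_{L^2}+\|\eta\|_{\cH^0}$ and
\[
\|\jx^{-1}w\|_{L^2}\lesssim\ell\lesssim\|\jx^{-1}w\|_{L^2}+\|\jx^{-1}\eta\|_{L^2}.
\]

Apply $\Lambda^N$ and $\Lambda^{N-1}$ to the two equations. The operator $\Lambda^{N-1}$ is differential, and the last factor $\Lambda$ only adds commutators. Time derivatives of the weights are given by the continuity equation. The terms with $N+1$ derivatives on $(n,u)$ combine into $(ic\Lambda-v\cdot\nabla)w$. In every other term, each factor $(n,u)$ has at most $N$ derivatives, and all but one have at most $N/2+1$. These terms are of three kinds.

(a) Terms linear in $\eta$, with coefficients depending only on $\rho_e$. They vanish when $\rho_e\equiv1$, so their coefficients are Schwartz. We separate the low frequencies of $u$ with $\chi$, and express the rest through $w$. Up to the errors \eqref{rem} below, these terms equal $B_1w+B_2\bar w$, where $B_i=\Op(b_i)$ and $b_i\in S^{0,-\infty}$.

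(b) Terms quadratic in $\eta$, with constant coefficients. Up to the same errors, each has the form $A[\eta]y$, where $A$ belongs to the class $\cA^0$ of Section~\ref{pseudo} and
\[
y\in\{w,\ \bar w,\ \Lambda^{N-1}\alpha_+,\ \Lambda^{N-1}\alpha_-\}.
\]
The less differentiated factor goes into $A[\eta]$. We use $w,\bar w$ for the high frequencies of a factor with exactly $N$ derivatives, and $\Lambda^{N-1}\alpha_\pm$ otherwise. All multipliers involved are then smooth.

(c) Terms containing $r_1$ or $r_2$; or both $\Phi$ and $\eta$; or two factors $\eta$ and a Schwartz coefficient; or three factors $\eta$. Their sum is $r'+r''$, with
\begin{equation}\label{rem}
\|\jx r'\|_{L^2}\lesssim\delta\ell+D+Z,\qquad\|r''\|_{L^2}\lesssim D^2.
\end{equation}

Thus
\begin{equation}\label{eqw}
\partial_tw=(ic\Lambda-v\cdot\nabla)w+B_1w+B_2\bar w+\sum A[\eta]y+r'+r''.
\end{equation}
In particular,
\begin{equation}\label{wflat}
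\|\partial_tw-i\Lambda w\|_{H^{-1}}\lesssim\ell+D+Z.
\end{equation}

\emph{Step 2: the linear terms.} Let $g$ be the escape function of Lemma~\ref{escape}. Let $Q$ be the Weyl quantization of
\[
q=\exp\big(\kappa(1-\chi(\xi))g\big)\in S^{0,0}.
\]
Modulo $S^{-1,-2}$, the form $2\re(Q(ic_e\Lambda+B_1)w,w)$ has symbol $-H_{c_e\la\xi\ra}q+qb_0$. Here $H_{c_e\la\xi\ra}$ is the Hamiltonian vector field, and $b_0\in S^{0,-\infty}$ is real and independent of $\kappa$. We have
\[
H_{c_e\la\xi\ra}=\frac{|\xi|}{\la\xi\ra}H_{c_e|\xi|}-\frac1{\la\xi\ra}\nabla c_e\cdot\nabla_\xi.
\]
Hence, for a large fixed $\kappa$ and some $c_0,C_0>0$,
\[
-H_{c_e\la\xi\ra}q+qb_0\le-c_0\jx^{-2}+C_0\jx^{-2}\la\xi\ra^{-1}.
\]
The difference of the two sides is a nonnegative symbol in $S^{0,-1}$. By the sharp G\aa rding inequality \eqref{garding}, the form is at most
\[
-c_0\|\jx^{-1}w\|_{L^2}^2+O\big(\|\jx^{-1}w\|_{H^{-1/2}}^2\big).
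\]

To remove $B_2$, put $B_3=\Op\big(qb_2/(ic_e\la\xi\ra)\big)$ and
\[
\mathcal F_0=(Qw,w)+\re(B_3\bar w,w).
\]
When $ic_e\Lambda$ acts on the two factors of the second term, the result cancels $2\re(QB_2\bar w,w)$ modulo $S^{-1,-\infty}$. All other contributions of $B_3$ are admissible or have symbols in $S^{-1,-\infty}$. By interpolation, the errors of order $-1$ are at most a small multiple of $\ell^2$ plus $O(\|\jx^{-1}\eta\|_{L^2}^2)$.

In particular, every real solution of $\partial_t\eta=\cL\eta$ satisfies
\begin{equation}\label{linmor}
\frac d{dt}\mathcal F_0+c_1\ell^2\lesssim\|\jx^{-1}\eta\|_{L^2}^2
\end{equation}
for some $c_1>0$. This uses only nontrapping, and the constants are locally uniform in $(h,\rho_e)$.

For the nonlinear equation, write
\[
ic\Lambda-v\cdot\nabla=ic_e\Lambda+P^\flat+P^\sharp,\qquad P^\flat=i(\sqrt{p'})'(1)\,n\Lambda-u\cdot\nabla.
\]
Both $P^\flat$ and $P^\sharp$ are skew-adjoint modulo order zero. The coefficients of $P^\sharp$ are $O(\delta\jx^{-3})+O(D^2)$, together with $M-2$ derivatives. Hence $QP^\sharp+(P^\sharp)^*Q$ gives an admissible term. So do $r'$ and $r''$. By Section~\ref{pseudo}, $QP^\flat+(P^\flat)^*Q$ and $QA[\eta]$ belong to $\cA^0$. We arrive at
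\begin{equation}\label{F0}
\frac d{dt}\mathcal F_0+c_1\ell^2\le\sum\re(A[\eta]y,w)+\text{admissible terms},
\end{equation}
where the sum is finite, $A\in\cA^0$, and $y$ is as in (b).

\emph{Step 3: the cubic terms.} Fix a term of the sum, and let $a_\pm(x,\xi,\zeta)$ be the symbols of $A$. Let $\iota=1$ if $y=w$ or $\Lambda^{N-1}\alpha_+$, and $\iota=-1$ otherwise. Define $\tilde A$ by the symbols
\[
\tilde a_\pm=\frac{a_\pm}{i(\pm\la\zeta\ra+\iota\la\xi\ra-\la\xi+\zeta\ra)}.
\]
By \eqref{div}, $\tilde A\in\cA^0$ if $\iota=1$, and $\tilde A\in\cA^{-1}$ if $\iota=-1$. We claim that
\begin{equation}\label{corr}
\frac d{dt}(\tilde A[\eta]y,w)=(A[\eta]y,w)+\text{admissible terms}.
\end{equation}

The flat linear flow contributes the operator $\tilde A[\cL_0\eta]+i\iota\tilde A[\eta]\Lambda-i\Lambda\tilde A[\eta]$. It equals $A[\eta]$ up to symbols in $S^{0,-1}$, whose contribution is $O(D\ell)$.

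The forcing of $\eta$ contributes $(\tilde A[F]y,w)$. By \eqref{F} and \eqref{Abound}, this is $O(D^2+(D+Z)\ell)$.

It remains to treat $\partial_ty-i\iota\Lambda y$ and $\partial_tw-i\Lambda w$. If $y=\bar w$, then $\tilde A[\eta]$ gains one derivative, and \eqref{wflat} gives $O(D(\ell+D+Z))$. If $y=\Lambda^{N-1}\alpha_\pm$, then $y$ is bounded in $H^1$ and its forcing is controlled in $L^2$ by \eqref{F}. The same bound follows.

Finally let $y=w$, and put $P=i(c-1)\Lambda-v\cdot\nabla$. By \eqref{eqw}, $\partial_tw-i\Lambda w-Pw$ is $O(\ell+D+Z)$ in $L^2$. The two terms containing $P$ add up to
\[
\big(([\tilde A[\eta],P]+(P+P^*)\tilde A[\eta])w,w\big).
\]
This operator has order zero, and the coefficients of $P$ are $O(\jx^{-3})+O(D)$. So the term is $O(D(\ell+D))$. This proves \eqref{corr}.

Now let $\mathcal F=\mathcal F_0-\sum\re(\tilde A[\eta]y,w)$. For small $\delta$, \eqref{F0} and \eqref{corr} give
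\[
\frac d{dt}\mathcal F+\frac{c_1}2\ell^2\lesssim D^2+Z^2.
\]
The cubic corrections are $O(\delta\|\eta\|_{\cH^N}^2)$, and $q$ is bounded below. G\aa rding's inequality and interpolation with $\|\eta\|_{\cH^0}\lesssim\eps$ therefore give $\|\eta\|_{\cH^N}^2\lesssim\mathcal F+O(\eps^2)$. Since $\mathcal F(0)\lesssim\eps^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Lemmas~\ref{radiation} and \ref{energy} give $I_T\lesssim\eps+\|Z\|_{L^2}+\delta I_T$. By Lemma~\ref{fgr}, $I_T\lesssim\eps+\delta^{1/2}I_T$, so $I_T\lesssim\eps$ if $\delta$ is small. Lemma~\ref{energy} then bounds $\|U\|_{\cH^N}$.
\end{proof}

The following corollary and Proposition~\ref{generic} complete the proof of Theorem~\ref{main}.

\begin{cor}\label{scat}
For the global solution, $z(t)\to0$ and $\|U(t)\|_{W^{1,\infty}}\to0$ as $t\to+\infty$. Moreover, there is $U_\infty\in\cH^N$ such that
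\[
\|U(t)-e^{t\cL_0}U_\infty\|_{\cH^s}\to0\qquad\text{for every }s<N.
\]
\end{cor}

\begin{proof}
The functions $D$ and $Z$ are Lipschitz and square integrable, so they tend to zero. Hence $z\to0$, $U\to0$ in $W^{1,\infty}$, and $B=B(\eta,\eta)\to0$ in $\cH^0$. By \eqref{F}, \eqref{BF} and the cubic estimate used for \eqref{Eb},
\[
(\partial_t-\cL_0)(\eta-B)=F^\sharp+F^\flat-\cN_0(\eta,\eta)-B(F,\eta)-B(\eta,F)\in L^2_tW^{M,6/5}.
\]
By \eqref{KT}, $e^{-t\cL_0}(\eta-B)$ converges in $\cH^0$. We conclude by interpolation with the $\cH^N$ bound.
\end{proof}

\section{Proof of Proposition \ref{generic}}

Nontrapping is an open condition by Lemma~\ref{escape}. We write the equation $Ln=\tau^2n$ in the local form
\begin{equation}\label{loc}
\Delta\varphi=n,\qquad\theta=\varphi-an,\qquad\dv(\rho_e\nabla\theta)=\tau^2n.
\end{equation}
Let primed quantities solve the same problem with $\rho_e',a',\tau'$. A direct computation gives
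\begin{multline}\label{green}
\dv\big[\rho_e(\theta\nabla\theta'-\theta'\nabla\theta)-\tau^2(\varphi\nabla\varphi'-\varphi'\nabla\varphi)\big]\\
=(\tau'^2-\tau^2)\theta n'-\theta\dv((\rho_e'-\rho_e)\nabla\theta')+\tau^2(a'-a)nn'.
\end{multline}
When the flux at infinity vanishes, it follows that
\begin{equation}\label{var}
(\tau'^2-\tau^2)\int\theta n'+\int(\rho_e'-\rho_e)\nabla\theta\cdot\nabla\theta'+\tau^2\int(a'-a)nn'=0.
\end{equation}
For real eigenfunctions, $\int\theta n'=-[n,n']$.

\subsection{Openness}

Suppose that $g+VR_0(k)g=0$ with $k>0$. By elliptic regularity and \eqref{defL}, $g$ is Schwartz with mean zero. The functions $n=R_0(k)g$ and $\varphi=-k^{-2}(n+\Delta^{-1}g)$ solve \eqref{loc} with $\tau=\la k\ra$. Apply \eqref{green} to this solution and its conjugate. The flux at infinity is a nonzero multiple of $\int_{|\xi|=k}|\hat g|^2$. Thus $\hat g$ vanishes on this sphere, and $n$ is a Schwartz eigenfunction.

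Such an eigenfunction gives a periodic solution $\re(e^{-i\tau t}\Psi)$ of the linear equation. Averaging \eqref{linmor} over a period shows that $\|\jx^{-1}\Psi\|_{H^2}\lesssim\|\jx^{-1}\Psi\|_{L^2}$. Since $\cL\Psi=-i\tau\Psi$, this bounds $\tau$, locally uniformly in $(h,\rho_e)$. For bounded $k$, invertibility of $I+VR_0(k)$ is stable under perturbation. Hence (H1) is open.

Under (H1), $J$ is locally constant and the $\lambda_j$ are continuous, so (H2) is open. Finally, let $\omega=\la k\ra$ with $k>0$, and let $G'=(G_1',G_2')\in\cY$. Then $\Gamma_\omega(G,G')=\la G,\Psi\ra$, where $\Psi=\int e^{i\omega t}e^{t\cL}P_cG'dt$ solves $\cL\Psi=-i\omega\Psi$. By Stone's formula, with $R(k)$ as in Section~\ref{linear}, its density is
\begin{equation}\label{Psi}
n_\Psi=(R(k)-R(-k))\big(-i\omega\dv G_1'-\dv(\rho_eG_2')\big).
\end{equation}
Thus $\Gamma_m$ is continuous, and (H3) is open.

\subsection{Density of (H1)}

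Let $\mathcal D$ be the set of pairs in $\mathcal P$ for which $\rho_e-1$ has compact support, $I+VR_0(0)$ is invertible, and no eigenfunction of $L$ has compact support. These pairs satisfy (H1). Indeed, a Schwartz eigenfunction with $\tau>1$ would solve the Helmholtz equation outside a ball, and would vanish there by Rellich's theorem. We show that $\mathcal D$ is dense.

Analytic functions $h$ are dense, as one sees by approximating $\log h'$ by polynomials. For such $h$, replace $\rho_e$ by $1+s(\rho_e-1)$. Then $I+VR_0(0)$ is an analytic Fredholm family near $0\le s\le1$, equal to $I$ at $s=0$. It is therefore invertible except at isolated $s$. So every nonempty open set contains a nonempty open set $\mathcal U$ on which $I+VR_0(0)$ is invertible and the eigenvalues are uniformly bounded.

For a pair in $\mathcal U$ with $\rho_e=1$ outside a ball, let $\mathcal K$ be the span of the compactly supported eigenfunctions. By analyticity they vanish outside that ball. Normalized ones are bounded in every $H^s$, so $\mathcal K$ is finite dimensional. Choose a pair minimizing $\dim\mathcal K$, and suppose that $\mathcal K\neq0$. Fix a frequency $\tau$ occurring in $\mathcal K$, and let $\mathcal K_\tau$ be the corresponding subspace. Then $k^2=\tau^2-1$ is nonzero; we take $\im k\ge0$.

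We construct a growing solution $(\tilde n,\tilde\varphi,\tilde\theta)$ of \eqref{loc}. Let
\[
e=\sum_jc_je^{i\zeta_j\cdot x},\qquad\zeta_j\in\mathbb C^3,\quad\zeta_j\cdot\zeta_j=k^2,
\]
where the vectors $\im\zeta_j$ are distinct and of length $2$. Put
\[
\tilde n=e+R_0(k)g,\qquad\tilde\varphi=-k^{-2}(\tilde n+\Delta^{-1}g).
\]
Then \eqref{loc} amounts to $(I+VR_0(k))g=-Ve$, where $Ke$ is interpreted as $-k^{-2}\nabla e$. This Fredholm equation is solvable under finitely many linear conditions on the $c_j$, and its solution has compact support. Using enough exponentials, we can satisfy these conditions with $e\ne0$, and also arrange that $\int\tilde\theta n=0$ for all $n\in\mathcal K_\tau$. Outside a ball, $\tilde\theta-\tau^2\tilde\varphi=\Delta^{-1}g$. Consequently the flux in \eqref{green} vanishes when this solution is paired with a compactly supported eigenfunction.

Now perturb $\rho_e$ by $s\psi$, with $\psi\in C_c^\infty$. By minimality, the perturbed space $\mathcal K$ has dimension at least $\dim\mathcal K$. By compactness, orthonormal eigenfunctions in it converge to an eigenbasis of $\mathcal K$ along a sequence $s\to0$. Formula \eqref{var}, applied with the limiting eigenfunctions, shows that the eigenvalues move by $O(s)$. Applied with $\tilde n$, it then gives
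\[
\int\psi\big(\nabla\tilde\theta\cdot\nabla\theta+\tau^2h''(\rho_e)\tilde nn\big)=0\qquad\text{for all }n\in\mathcal K_\tau.
\]
Since $\psi$ is arbitrary, $\nabla\tilde\theta\cdot\nabla\theta=0$ outside a ball.

Take $n$ real and nonzero. Outside the ball, $\theta=\varphi$ is harmonic and decays. Assume, after relabeling, that $c_1\ne0$. In a cone around $-\im\zeta_1$, the first exponential dominates the rest of $\nabla\tilde\theta$ by an exponential factor. So $\zeta_1\cdot\nabla\theta$ decays exponentially in this cone. Being harmonic, it has a convergent expansion at infinity, and therefore vanishes. Taking imaginary parts, $\theta$ is constant along par\-al\-lel lines, so $\theta=\varphi=0$ near infinity. Unique continuation for the elliptic system satisfied by $(\varphi,\theta)$ gives $n=0$, a contradiction. Hence $\mathcal D$ is dense.

\subsection{Density of (H2) and (H3)}

The following lemma localizes variations of the pressure law.

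\begin{lem}\label{plateau}
Let $\mathcal U\subset\mathcal P$ be open. Suppose that continuous functions $f_1,\dots,f_r$ on $\R^3$ are attached to each pair in $\mathcal U$, that $f_r$ depends continuously on the pair, locally uniformly in $x$, and that
\[
\sum_{i=1}^r\int f_i\,\gamma^{(i)}(\rho_e)\,dx=0\qquad\text{for all }\gamma\in C_c^\infty((0,\infty)\setminus\{1\}).
\]
Then $f_r$ vanishes outside a ball for every pair in $\mathcal U\cap\mathcal D$.
\end{lem}

\begin{proof}
Let $\rho_e=1$ outside a closed ball $\mathcal B_0$, and let $\mathcal B$ be a closed ball disjoint from $\mathcal B_0$. Choose $\psi\in C_c^\infty(\R^3\setminus\mathcal B_0)$ with $\{\psi=1\}=\mathcal B$. For all but countably many $s$, the set $\{\rho_e+s\psi=1+s\}$ equals $\mathcal B$ up to a null set. For such a small $s\ne0$, apply the hypothesis to $(h,\rho_e+s\psi)$ and
\[
\gamma(\rho)=(\rho-1-s)^r\chi\big((\rho-1-s)/t\big).
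\]
As $t\to0$, the derivatives of order at most $r$ stay bounded. They tend to zero pointwise, except that $\gamma^{(r)}(1+s)=r!$. Dominated convergence gives $\int_{\mathcal B}f_r=0$ for the perturbed pair. Let $s\to0$ and vary $\mathcal B$.
\end{proof}

We start from a nonempty open set $\mathcal U$ on which (H1) holds and $J$ is constant, and shrink it finitely many times. At a pair in $\mathcal U\cap\mathcal D$, each $n_j$ is a nonzero decaying solution of $\Delta n_j=\mu_j^2n_j$ outside a ball, where $\mu_j=(1-\lambda_j^2)^{1/2}$. It is analytic there, and an expansion in spherical harmonics gives
\begin{equation}\label{yuk}
\|n_j(R\,\cdot)\|_{L^2(S^2)}\simeq R^{-1}e^{-\mu_jR}\qquad(R\to\infty).
\end{equation}

\emph{Simplicity.} Restrict to the open set where the number of distinct eigenvalues is maximal. The multiplicities are locally constant there. If one exceeds $1$, choose two real orthonormal eigenfunctions $n,n'$ for that eigenvalue, depending continuously on the pair. Replace $h$ by $h+s\gamma$ in \eqref{var}. Since the eigenvalue does not split, we obtain $\int\gamma'(\rho_e)nn'=0$. Lemma~\ref{plateau} gives $nn'=0$ near infinity, which contradicts analyticity. So the eigenvalues are simple.

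\emph{Nonresonance.} By \eqref{var}, the derivative of $\lambda_j$ in the direction $\gamma$ is $\frac12\lambda_j\int\gamma'(\rho_e)n_j^2$. If $\omega_m$ were constant on an open set for some $m\ne0$, Lemma~\ref{plateau} would give $\sum m_j\lambda_jn_j^2=0$ near infinity. This contradicts \eqref{yuk}, since the $\mu_j$ are distinct. Only finitely many $m$ are involved locally, so we can shrink $\mathcal U$ until (H2) holds and $\cM$ is constant.

\emph{The golden rule.} Suppose that $\Gamma_m=0$ on a nonempty open subset of $\mathcal U$, and fix a pair in that subset and in $\mathcal D$. Let $\omega_m=\la k\ra$ and $r=|m|$. Take $G'=(\Pi f,0)$ with $f\in C_c^\infty$, and let $\Psi$ be as in \eqref{Psi}.

The operator $T(k)=(I+VR_0(k))^{-1}$ is an automorphism of the mean zero functions in $X$, and the functions $\dv f$ are dense among these. We can therefore choose $f$ so that the Fourier transform of $T(k)\dv f$ does not vanish identically on $|\xi|=k$. Then $n_\Psi$ contains a nonzero outgoing wave. It is analytic and not identically zero outside a ball.

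By the Cauchy--Schwarz inequality for $\Gamma_{\omega_m}$, the quantity $\la G_m,\Psi\ra$ vanishes throughout the open set. It depends on $h$ only through $a_i=h^{(i)}(\rho_e)$, $1\le i\le r$. It is built by finitely many products, eigenprojections and resolvents of $L$, so it is differentiable under compactly supported variations of the $a_i$. In each term of the derivative, the variation of one $a_i$ occurs once. We transpose the operators acting on that variation; they preserve smoothness by elliptic regularity. The derivative in the direction $\gamma$ thus takes the form $\sum_i\int f_i\gamma^{(i)}(\rho_e)$, with smooth $f_i$.

The coefficient $a_r$ enters only through the term $-\nabla\big(a_r\prod_jn_j^{m_j}/m!\big)$ in the second component of $G_m$. The velocity $u_\Psi$ of $\Psi$ satisfies $\dv(\rho_eu_\Psi)=i\omega_mn_\Psi$. Hence
\[
f_r=-\frac{i\omega_m}{m!}\,\overline{n_\Psi}\prod_jn_j^{m_j}.
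\]
Near infinity this is a product of analytic functions, none identically zero. This contradicts Lemma~\ref{plateau}. So each $\Gamma_m$ is positive on an open dense subset of $\mathcal U$, and Proposition~\ref{generic} is proved. \qed

\section{Appendix: analytical tools}

\subsection{Linear decay}\label{linear}

For $\im k\ge0$, the operators $R_0(k)$ and $KR_0(k)$ are convolutions with
\[
\frac{e^{ik|x|}}{4\pi|x|}\qquad\text{and}\qquad\frac{x}{4\pi|x|}\int_0^1se^{iks|x|}ds.
\]
Together with two derivatives in $k$, they are continuous and uniformly bounded as Hilbert--Schmidt operators from $X$ to $\jx^4L^2$. Since $-\Delta R_0=I+k^2R_0$, the operator $I+VR_0(k)$ on $X$ is multiplication by $c_e^2$ plus a compact operator. It is Fredholm of index zero, and it is $C^2$ in $k$ with polynomial bounds.

We use the nontrapping resolvent estimate \cite{Rob,VZ} in the following form. Let $P=-\dv(c_e^2\nabla)+W$, with $c_e$ nontrapping and $W$ real and Schwartz. Then, for large $|\re k|$ and $0<\im k\le1$,
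\begin{equation}\label{nt}
\|\jx^{-1}(P-k^2)^{-1}\jx^{-1}\|_{L^2\to L^2}\lesssim|k|^{-1}.
\end{equation}
The next two proofs follow the schemes of \cite{JK} and \cite{RS}.

\begin{lem}\label{local}
Under \textup{(H1)}, the spectrum of $L$ consists of finitely many eigenvalues of finite multiplicity in $(0,1)$ and an absolutely continuous part in $[1,\infty)$. For each integer $s\ge0$, with $C$ independent of $s$,
\[
\|\jx^{-4}e^{t\cL}P_c\Pi f\|_{H^s}\lesssim\la t\ra^{-3/2}\|\jx^4f\|_{H^{s+C}}.
\]
\end{lem}

\begin{proof}
Put $T(k)=(I+VR_0(k))^{-1}$, so that $R(k)=(L-1-k^2)^{-1}=R_0(k)T(k)$. By (H1), $T(k)$ exists near each real $k$, including $k=0$. Analytic Fredholm theory gives the assertion on the eigenvalues. Continuity up to the real axis gives absolute continuity on $[1,\infty)$.

For large $k$, let $g=T(k)g_0$, $n=R_0(k)g$, and $\nu=\|g_0\|_X+\|\jx^{-4}Kn\|_{L^2}$. Conjugation by $a^{1/2}$ puts $L-1-\nabla\rho_e\cdot K$ in the form $P$. By \eqref{nt} and elliptic regularity,
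\[
\|\jx^{-1}n\|_{H^2}+\|g\|_X\lesssim|k|\nu.
\]
The identity $Kn=-k^{-2}(\nabla n+Kg)$ then gives $\|\jx^{-4}Kn\|_{L^2}\lesssim\nu/|k|$. Hence $\|T(k)\|\lesssim|k|$. Differentiating the inverse, we see that $T$ has two polynomially bounded derivatives on $\R$.

Write $P_c$ also for the continuous projection of $L$. For integers $j$ and $l\ge0$, Stone's formula reads
\[
KL^{j/2}e^{it\sqrt L}P_cg=\frac1{\pi i}\int_\R e^{it\la k\ra}\la k\ra^{j-2l}KR(k)L^lg\;k\,dk.
\]
Take $l=\lceil j/2\rceil+C$. Integrate by parts once, using $ke^{it\la k\ra}=(it)^{-1}\la k\ra\partial_ke^{it\la k\ra}$. Van der Corput's lemma, with $\partial_k^2\la k\ra=\la k\ra^{-3}$, gives a further factor $|t|^{-1/2}$. The left side is thus $O(\la t\ra^{-3/2}\|L^lg\|_X)$ in $\jx^4L^2$. Higher derivatives follow by increasing $j$ and using local elliptic regularity.

Finally, if $f=(f_1,f_2)$, then the density of $e^{t\cL}P_c\Pi f$ is
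\[
n=\cos(t\sqrt L)P_c\dv f_1-\frac{\sin(t\sqrt L)}{\sqrt L}P_c\dv\big(f_2+(\rho_e-1)\Pi f_2\big).
\]
Its fields are $E=Kn$ and $u=-(K-\nabla a)L^{-1}\partial_tn$, where $\nabla a$ denotes the operator $n\mapsto\nabla(an)$. The estimate follows.
\end{proof}

The Klein--Gordon group satisfies $\|e^{it\Lambda}\Lambda^{-3}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$. By \cite[Theorem 10.1]{KT}, the endpoint Strichartz estimates hold in $L^2_tL^{6,2}_x$, with a fixed loss of derivatives. Since $\jx^{-1}\in L^{3,\infty}$, solutions of $\partial_tU=\cL_0U+F$ satisfy
\begin{equation}\label{KT}
\|U\|_{L^\infty_t\cH^s}+\|U\|_{L^2_tD^s}\lesssim\|U(0)\|_{H^{s+C}}+\|F\|_{L^2_tW^{s+C,6/5}}.
\end{equation}

\begin{lem}\label{stri}
Under \textup{(H1)}, if $\partial_tU=\cL U+F$, then $\|P_cU\|_{L^2_tD^s}$ is bounded by the right side of \eqref{KT}, with a larger $C$.
\end{lem}

\begin{proof}
Let $U^0$ solve the flat problem with the same data and source, and let $U^1=P_c(U-U^0)$. Then $U^1(0)=0$ and $(\partial_t-\cL)U^1=P_c\cV U^0$. By \eqref{KT}, Lemma~\ref{local} and Young's inequality, $\jx^{-4}U^1$ is controlled in $L^2_tH^{s+C}$. Now apply \eqref{KT} to $(\partial_t-\cL_0)U^1=\cV U^1+P_c\cV U^0$. The projection $P_d$ is bounded on all the spaces involved, since $\Phi_j\in\cY$.
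\end{proof}

\subsection{Pseudo-products and pseudodifferential operators}\label{pseudo}

We have
\[
\la\xi\ra+\la\zeta\ra-\la\xi+\zeta\ra=\frac{1+2(\la\xi\ra\la\zeta\ra-\xi\cdot\zeta)}{\la\xi\ra+\la\zeta\ra+\la\xi+\zeta\ra}\gtrsim\frac1{\min(\la\xi\ra,\la\zeta\ra)}.
\]
Consequently
\begin{equation}\label{div}
\begin{split}
|\pm\la\zeta\ra+\la\xi\ra-\la\xi+\zeta\ra|&\gtrsim\la\zeta\ra^{-1},\\
|\pm\la\zeta\ra-\la\xi\ra-\la\xi+\zeta\ra|&\gtrsim\la\xi\ra\la\zeta\ra^{-2}.
\end{split}
\end{equation}
The reciprocals of these two expressions are symbols in $\xi$ of orders $0$ and $-1$. Their seminorms, and those of their $\zeta$ derivatives, grow polynomially in $\zeta$.

Express $\cN_0$ in the variables $\alpha_\pm$ and divide its symbols by the corresponding phases. This defines a real bilinear operator $B$ with
\begin{equation}\label{nf}
B(\cL_0U,U)+B(U,\cL_0U)-\cL_0B(U,U)=\cN_0(U,U).
\end{equation}
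It is $\Pi$ composed with a bilinear multiplier whose symbol is smooth, with polynomially bounded derivatives. After division by $\la\xi\ra^C\la\zeta\ra^C$, this symbol has an integrable kernel. Hence, for $1<r<\infty$ and $1/r=1/p+1/q$,
\begin{equation}\label{holder}
\|B(U,U')\|_{L^r}\lesssim\|U\|_{W^{C,p}}\|U'\|_{W^{C,q}},
\end{equation}
where we take $C$ even so that the endpoints $p,q=\infty$ are included.

For $|i|\le1$, let $\cA^i$ be the class of operators
\[
A[U]=\sum_\pm\int e^{ix\cdot\zeta}\Op\big(a_\pm(\cdot,\cdot,\zeta)\big)\widehat{\alpha_\pm}(\zeta)\,d\zeta.
\]
Here the possibly matrix valued symbols $a_\pm$ are smooth in $\zeta$ with values in $S^{i,0}$. Each seminorm of $\partial_\zeta^\gamma a_\pm$ is required to be $O(\la\zeta\ra^{N/2+C})$, with $C$ depending only on that seminorm and on $\gamma$.

Only a fixed number of seminorms is used in this paper, so we may assume $N/2+C\le M-4$ for all of them. The kernel argument above, applied in $\zeta$, shows that the symbol of $A[U]$ satisfies the standard estimates of order $i$ up to any fixed number of derivatives. In particular, for $|s|\le1$ and $j=0,1$,
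\begin{equation}\label{Abound}
\|\jx^jA[U]\|_{H^{s+i}\to H^s}\lesssim\|\jx^jU\|_{W^{M-4,\infty}}.
\end{equation}

If $P=\Op(p)$ with $p\in S^{j,0}$ and $|j|\le1$, then $Pe^{ix\cdot\zeta}=e^{ix\cdot\zeta}\Op(p(x,\xi+\zeta))$. By Peetre's inequality and the composition formula, the symbols of $PA$ and $AP$ are $p(x,\xi+\zeta)a_\pm$ and $a_\pm p$, modulo $S^{i+j-1,-1}$, with bounds of the same type in $\zeta$. In particular, a commutator with a scalar $P$ gains one order in $\xi$.

We also use the sharp G\aa rding inequality for the metric $\jx^{-2}dx^2+\la\xi\ra^{-2}d\xi^2$ \cite[Theorem 18.6.7]{Hor}. If $0\le q\in S^{0,j}$, then
\begin{equation}\label{garding}
\re(\Op(q)w,w)\ge-O\big(\|\jx^{(j-1)/2}w\|_{H^{-1/2}}^2\big).
\end{equation}

\subsection{The escape function}

The following construction is standard; compare \cite{Doi}.

\begin{lem}\label{escape}
For a nontrapping pair there is a real function $g$, homogeneous of degree zero in $\xi$ and satisfying the $S^{0,0}$ estimates for $|\xi|\ge1$, such that $H_{c_e|\xi|}g\gtrsim\jx^{-2}$. Nearby pairs are nontrapping, and the same $g$ works for them.
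\end{lem}

\begin{proof}
Write $\mathsf H=H_{c_e|\xi|}$. The function $g_0=x\cdot\xi/(c_e|\xi|)$ satisfies $\mathsf Hg_0=1-x\cdot\nabla c_e/c_e$. Choose $0\le\psi\in C_c^\infty$ with $\psi\ge|x\cdot\nabla c_e|/c_e-1/4$, and let $g_1=-\int_0^\infty\psi(x(s))ds$ along the flow. Far from the origin, outgoing rays do not turn back. By nontrapping and compactness, the time spent in the support of $\psi$ is therefore uniformly bounded. Thus $g_1$ is smooth and bounded, and $\mathsf Hg_1=\psi$.

For large $R$, the function $g_2=g_0+\chi(x/R)g_1$ satisfies $\mathsf Hg_2\ge1/2$. Moreover, $\mathsf Hg_2-1$ decays rapidly, and $|g_2\mathsf H\jx|\le\jx+O(1)$. For large $R'$, it follows that $g=g_2/(R'+\jx)$ satisfies $\mathsf Hg\ge(R'+\jx)^{-2}$. The lower bounds for $\mathsf Hg$ and $\mathsf Hg_2$ persist, up to a factor $2$, under small Schwartz perturbations of $c_e$. The second of them implies nontrapping.
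\end{proof}

\end{document}
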